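\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\qed}{\hspace*{\fill}\rule{7pt}{7pt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tower}{\mathrm{Tower}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}

\title{A Tower of Logarithmic Height for the Removal Properties of Linear Systems and Polynomial Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shapira, and independently Kr\'al', Serra and Vena, proved the following for every system $Mx=b$ of $\ell$ independent linear equations in $p$ unknowns. For each $\delta>0$ there is an $\epsilon>0$ such that a subset of $\{1,\ldots,n\}$ with at most $\epsilon n^{p-\ell}$ solutions can be made solution-free by deleting $\delta n$ elements. Their proofs use hypergraph removal and give Ackermann-type bounds. We show that for every system one can take $1/\epsilon$ to be a tower of twos of height $O(\log(1/\delta))$, which is the best bound known even for the single equation $x+y=z$. Over prime fields the bound does not depend on the coefficients, and it extends to a removal lemma for arbitrary polynomial progressions $x+P_1(y),\ldots,x+P_p(y)$.
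\end{abstract}

\section{Introduction}\label{intro}

A removal lemma says that if a pattern is rare in a large structure, then a small part of the structure meets every occurrence of it. The first such result was the triangle removal lemma of Ruzsa and Szemer\'edi \cite{RuS}. Let $\Tower(h)$ denote a tower of twos of height $\lceil h\rceil$. If a $\delta$ fraction of the pairs of vertices may be deleted, then the original proof requires the density of triangles to be at most $1/\Tower(\delta^{-O(1)})$. Fox \cite{Fox} lowered the height of the tower to $O(\log(1/\delta))$, and this remains the best known bound. Much less is known for hypergraphs. The proofs of the hypergraph removal lemma \cite{Gow07,NRS,RS} give bounds whose level in the Ackermann hierarchy grows with the uniformity. Moshkovitz and Shapira \cite{MS} showed that such growth is unavoidable in the regularity lemmas on which these proofs rest.

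This paper concerns the arithmetic version of the problem. Write $[n]=\{1,\ldots,n\}$. Throughout, $M$ is an $\ell\times p$ matrix of rank $\ell$.

\begin{definition}[Removal with parameters $(\delta,\epsilon)$]\label{defremoval}
Let $\Omega$ be either $[n]$ or a finite field. The system $Mx=b$ has {\em $(\delta,\epsilon)$-removal in $\Omega$} if the following holds for all $S_1,\ldots,S_p\subseteq\Omega$. If $S_1\times\cdots\times S_p$ contains at most $\epsilon|\Omega|^{p-\ell}$ solutions, then all of them can be destroyed by deleting at most $\delta|\Omega|$ elements from each $S_i$.
\end{definition}

The version for one set $S$ follows by taking every $S_i$ equal to $S$ and replacing $\delta$ by $\delta/p$. Green \cite{Green} proved a removal lemma for one equation and conjectured one for homogeneous systems. The conjecture was settled in the following form.

\begin{theo}[Shapira \cite{Sha}; Kr\'al', Serra and Vena \cite{KSV2}]\label{old}
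For every integer system $Mx=b$ and every $\delta>0$ there is an $\epsilon>0$ such that the system has $(\delta,\epsilon)$-removal in $[n]$ for all $n$.
\end{theo}

Both proofs encode the system in a hypergraph, as do the later extensions to abelian groups \cite{Sze,KSV3,Vena}. They therefore give Ackermann-type bounds, a drawback discussed in the concluding section of \cite{Sha}.

Better bounds are known in special cases. A single equation can be encoded in a graph, and so can certain special systems \cite{KSV1}. For these, Fox's bound applies. Systems of complexity one can be treated by Fourier analysis; see \cite{DGKR} for a recent account. For a single equation in a vector space over a fixed finite field, Fox, Lov\'asz and Sauermann \cite{FL,FLS} obtained polynomial bounds. Finally, if the system is translation invariant and the sets $S_i$ are all equal, then removal follows from Szemer\'edi's theorem and inherits its far better bounds. None of this covers the pattern $x,y,x+y,x+2y$, or four-term progressions whose terms come from four different sets. As far as we know, hypergraph removal has remained the only source of bounds for general systems.

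We prove that a bound of Fox's shape holds for every system. Let $\|M\|$ be the largest absolute value of an entry of $M$.

\begin{theo}[Main Result]\label{main}
For every $p$ there is a $C=C(p)$ such that, for all $n$ and all $0<\delta\le 1/2$, every integer system $Mx=b$ in $p$ unknowns has $(\delta,\epsilon)$-removal in $[n]$ with
$$
1/\epsilon=\Tower\big(C\log(\|M\|/\delta)\big).
$$
\end{theo}

Over a prime field the coefficients play no role.

\begin{theo}\label{field}
For every $p$ there is a $C=C(p)$ such that, for all primes $q$ and all $0<\delta\le1/2$, every system $Mx=b$ over $\F_q$ in $p$ unknowns has $(\delta,\epsilon)$-removal in $\F_q$ with $1/\epsilon=\Tower(C\log(1/\delta))$.
\end{theo}

Both results follow from the case $k=1$ of a removal lemma for polynomial progressions. Counting such progressions in finite fields has been studied extensively (see \cite{Pel,Kuca}), but we do not know of an earlier removal lemma for general polynomial progressions, even a qualitative one.

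\begin{theo}\label{polythm}
For all $p,k\ge1$ there is a $C=C(p,k)$ with the following property. Let $q$ be a prime, let $d\ge0$, and let $P_1,\ldots,P_p\in\F_q[y_1,\ldots,y_d]$ have degree at most $k$. Let $0<\delta\le1/2$ and $1/\epsilon=\Tower(C\log(1/\delta))$. Suppose that $S_1,\ldots,S_p\subseteq\F_q$ and that at most $\epsilon q^{d+1}$ pairs $(x,y)\in\F_q\times\F_q^d$ satisfy
\begin{equation}\label{config}
x+P_1(y)\in S_1,\quad\ldots,\quad x+P_p(y)\in S_p .
\end{equation}
Then one can delete at most $\delta q$ elements from each $S_i$ so that no pair satisfies (\ref{config}).
\end{theo}

The proof uses no hypergraphs. Its outline is that of Fox \cite{Fox} (see also \cite{CF}, and \cite{HST} for a version in $\F_2^n$): an entropy bounded by $O(\log(1/\delta))$ grows by a constant in each round. We need two deep results. One is Manners' quantitative inverse theorem for the Gowers norms \cite{Man}. The other is the equidistribution theorem of Green and Tao \cite{GT}, with the dependence on dimension established by Tao and Ter\"av\"ainen \cite{TT}. The main new step is Lemma \ref{repair}. It turns a fractional cover of almost all configurations into a fractional cover of all of them, at almost no extra cost.

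Section \ref{overview} states two lemmas and derives Theorems \ref{main}--\ref{polythm} from them. Section \ref{nil} collects the results on nilmanifolds that we quote. The two lemmas are proved in Sections \ref{seccover} and \ref{secrepair}, and Section \ref{concluding} contains remarks and open problems.

\section{Proof Overview}\label{overview}

We work in the setting of Theorem \ref{polythm}. After translating the sets $S_i$ we may assume that $P_i(0)=0$ for all $i$. If $P_i=P_j$ for some $i\ne j$, we replace $S_i$ by $S_i\cap S_j$ and discard the index $j$. If only one index remains, then its set has at most $\epsilon q$ elements and we delete all of them. So we assume from now on that $p\ge2$ and that the $P_i$ are distinct and have zero constant term. Put $V=\F_q\times\F_q^d$. For $v=(x,y)\in V$ and functions $f_i:\F_q\to\R$ write
$$
\psi_i(v)=x+P_i(y),\qquad \Lambda(f_1,\ldots,f_p)=\E_{v\in V}\prod_{i=1}^p f_i(\psi_i(v)).
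$$
Here $\E$ denotes a uniform average. If $v$ is uniform in $V$, then each $\psi_i(v)$ is uniform in $\F_q$.

All implied constants depend only on $p$ and $k$, and logarithms are natural. A quantity is {\em elementary in $K$} if for $K\ge2$ it is bounded by the result of applying $O(1)$ exponentials to $K$. We write $E(K)$ for such an iterated exponential, rounded up to an integer. It may change from one occurrence to the next. The integer $s=s(p,k)$ is fixed in Claim \ref{pet}, and the standard terms in the next definition are recalled in Section \ref{nil}.

\begin{definition}[Structured function]\label{structured}
Let $G/\Gamma$ be a nilmanifold. A polynomial sequence $g:\Z^D\to G$ is {\em periodic} if $g(0)=1$ and $g(v)\Gamma$ depends only on $v$ modulo $q$. A function $f:\F_q\to\R$ is {\em $K$-structured} if $f(x)=F(g(x)\Gamma)$, where $G/\Gamma$ has degree $s$ and has dimension and complexity at most $K$, the sequence $g:\Z\to G$ is periodic, and $\|F\|_{\Lip}\le K$.
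\end{definition}

In this section we need only one property of these functions. It follows by passing to the product nilmanifold.

\begin{itemize}
\item[$(*)$] If $r\le K$, the functions $f_1,\ldots,f_r$ are $K$-structured, and $\Phi:[-K,K]^r\to\R$ has Lipschitz norm elementary in $K$, then $\Phi(f_1,\ldots,f_r)$ is $E(K)$-structured.
\end{itemize}

We call functions $t_1,\ldots,t_p:\F_q\to[0,1]$ an {\em $\eta$-almost cover} if $\sum_i t_i(\psi_i(v))\ge1$ for all but an $\eta$ fraction of the $v\in V$. The first lemma says that sets with few configurations nearly avoid some structured almost cover.

\begin{lemma}\label{cover}
For $0<\eta\le1/2$ there is a $K=E(1/\eta)$ with the following property. If $q\ge K$ and $\Lambda(1_{S_1},\ldots,1_{S_p})\le1/K$, then there is an $\eta$-almost cover $t_1,\ldots,t_p$ such that each $t_i$ is $K$-structured and $\E\,1_{S_i}t_i\le\eta$.
\end{lemma}

This alone says nothing about the configurations that we must destroy, since they may all lie in the exceptional $\eta$ fraction of $V$. The second lemma removes the exceptions.

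\begin{lemma}\label{repair}
For every integer $K\ge2$ there is a $K'=E(K)$ with the following property. Let $q\ge K'$, let $w_1,\ldots,w_p$ be non-negative $K$-structured functions of mean $1$, and let $t_1,\ldots,t_p$ be any $(1/K')$-almost cover. Then there are $K'$-structured functions $\tilde t_i:\F_q\to[0,1]$ such that
\begin{enumerate}
\item $\sum_i\tilde t_i(\psi_i(v))\ge 7/8$ for {\em every} $v\in V$;
\item $\sum_i\E\,w_i\tilde t_i\le\sum_i\E\,w_it_i+1/8$.
\end{enumerate}
\end{lemma}

The functions $t_i$ in Lemma \ref{repair} are arbitrary, and $K'$ does not depend on them. This allows us to combine the two lemmas without circularity.

\paragraph{Proof of Theorem \ref{polythm}:}
Choose a maximal family $v_1,\ldots,v_r$ of pairs satisfying (\ref{config}) such that, for each $i$, the elements $\psi_i(v_1),\ldots,\psi_i(v_r)$ are distinct. By maximality, deleting these elements from $S_i$ for every $i$ destroys all configurations. So suppose that $r>\delta q$. We will derive a contradiction.

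Let $\mu_i(f)=\frac1r\sum_{j}f(\psi_i(v_j))$. Then
\begin{equation}\label{dense}
\mu_i(f)\le\delta^{-1}\,\E\,1_{S_i}f\qquad\mbox{for every }f\ge0 .
\end{equation}
For positive functions $w_1,\ldots,w_p$ of mean $1$ define the potential $\Psi=\sum_i\mu_i(\log w_i)$. By Jensen's inequality and (\ref{dense}),
\begin{equation}\label{cap}
\Psi\le\sum_i\log\mu_i(w_i)\le p\log(1/\delta).
\end{equation}
We start with $w_i=1$ for all $i$, so that $\Psi=0$.

Suppose that the current functions $w_i$ are $K$-structured, where $K\ge1/\delta$. Take $K'$ from Lemma \ref{repair}, apply Lemma \ref{cover} with $\eta=\min(1/K',\delta/(8p))$, and apply Lemma \ref{repair} to the resulting functions $t_i$. This is legitimate provided that $q\ge E(K)$ and $\epsilon\le1/E(K)$. By (\ref{dense}) we have $\sum_i\mu_i(t_i)\le1/8$. Averaging item 1 of Lemma \ref{repair} over $v_1,\ldots,v_r$ gives $\sum_i\mu_i(\tilde t_i)\ge7/8$. Together with item 2, this shows that the functions $h_i=\tilde t_i-t_i$ satisfy
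$$
\sum_i\big(\mu_i(h_i)-\E\,w_ih_i\big)\ge1/2 .
$$
Put $\lambda=1/(4p)$ and replace $w_i$ by $w_ie^{\lambda h_i}/Z_i$, where $Z_i=\E\,w_ie^{\lambda h_i}$. We have $|h_i|\le1$, and $e^a\le1+a+a^2$ for $|a|\le1$. Hence $-\lambda\le\log Z_i\le\lambda\,\E\,w_ih_i+\lambda^2$. So $\Psi$ grows by at least $\lambda/2-p\lambda^2=1/(16p)$. By $(*)$ the new functions are $E(K)$-structured.

Fix one iterated exponential $E$ that suffices for all the requirements of the last paragraph. Put $K_0=\lceil1/\delta\rceil$, $K_{j+1}=E(K_j)$ and $J=\lfloor16p^2\log(1/\delta)\rfloor+1$. Then $K_J\le\Tower(O(\log(1/\delta)))$, so we can choose $C$ such that $\epsilon\le K_J^{-pk}$. If $q\ge K_J$, we can perform $J$ rounds, which contradicts (\ref{cap}).

If $q<K_J$, consider the $p$ equations $\psi_i(v)=\psi_i(v_1)$. Each has degree at most $k$, and they have a common solution. By Warning's second theorem \cite{War} they have at least $q^{d+1-pk}>\epsilon q^{d+1}$ common solutions. All of these satisfy (\ref{config}), which is again a contradiction. \qed

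\bigskip

To deduce Theorem \ref{field} we rescale the unknowns so that the system becomes translation invariant. The same device was used by Altman \cite{Alt}.

\paragraph{Proof of Theorem \ref{field}:}
If $q\le\max(p,1/\delta)$ and $C$ is large, then $\epsilon q^{p-\ell}<1$ and there is nothing to destroy. So let $q>\max(p,1/\delta)$. The solutions form a coset $a+U$ of a subspace of dimension $p-\ell$. If some coordinate $i$ vanishes on $U$, it is enough to delete $a_i$ from $S_i$. Otherwise, since $q>p$, some $u\in U$ has no zero coordinate. Extend it to a basis $u,u^1,\ldots,u^d$ of $U$, where $d=p-\ell-1$. The solutions are then parametrized bijectively by
$$
x_i=a_i+u_i\big(x+P_i(y)\big),\qquad P_i(y)=u_i^{-1}\sum_{j=1}^d u_i^jy_j .
$$
Apply Theorem \ref{polythm} with $k=1$ to the sets $u_i^{-1}(S_i-a_i)$. \qed

\paragraph{Proof of Theorem \ref{main}:}
We may assume that the entries of $b$ are at most $p\|M\|n$ in absolute value, since otherwise $[n]^p$ contains no solution. Let $D=2(p\|M\|)^p$ and choose a prime $q$ with $Dn<q\le2Dn$. Every minor of $M$ is smaller than $q$ in absolute value, so $M$ has rank $\ell$ over $\F_q$. A vector in $[n]^p$ solves the system over $\Z$ exactly when it solves it modulo $q$. Since $\epsilon n^{p-\ell}\le\epsilon q^{p-\ell}$, we can apply Theorem \ref{field} with $\delta/(2D)$ in place of $\delta$. This deletes at most $\delta n$ elements from each set, and $\log(2D/\delta)=O(\log(\|M\|/\delta))$. \qed

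\subsection{Overview of the Proof of Lemma \ref{repair}}

Suppose that we could perturb any given $v\in V$ to a random $v'\in V$ with three properties:
\begin{enumerate}
\item[(a)] the distribution of $v'$ has bounded density;
\item[(b)] the distribution of $\psi_i(v')$ depends only on $\psi_i(v)$;
\item[(c)] $w_i(\psi_i(v'))$ is close to $w_i(\psi_i(v))$.
\end{enumerate}
By (b) we could define $\tilde t_i(\psi_i(v))$ as the expectation of $t_i(\psi_i(v'))$. Then (a) would give item 1 of the lemma, because $v'$ is unlikely to be exceptional. If the perturbation also preserves the uniform distribution, then (c) would give item 2. For a linear system and weights built from a few characters, one can add to $v$ a random element of a Bohr set. This is close to the smoothing used in \cite{Green}.

In general we write all the weights in terms of one sequence $g$ on $G/\Gamma$, and map $v$ to the point $\xi(v)=(g(\psi_i(v))\Gamma)_{i\le p}$. We find a subnilmanifold $X$ of $(G/\Gamma)^p$ that contains all these points and in which they are equidistributed. We then choose $v'$ so that $\xi(v')$ is near $\xi(v)$. To get an approximate form of (b), we also need equidistribution of the pairs $(\xi(v),\xi(v'))$ with $\psi_i(v)=\psi_i(v')$.

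We reach this situation by lowering a dimension repeatedly, as in the factorization theorem of \cite{GT} and its periodic version due to Candela and Sisask \cite{CS}. Each step only raises the parameters to a power, so the total cost is elementary. Unlike the counting lemma of \cite{GTreg}, the argument never identifies $X$ explicitly. For this reason it is insensitive to the coefficients and works for polynomials.

\section{Background on Nilmanifolds}\label{nil}

We follow the conventions of \cite{GT}. Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. A filtration of degree $s$ is a chain $G=G_0=G_1\supseteq G_2\supseteq\cdots$ of closed connected rational subgroups with $[G_i,G_j]\subseteq G_{i+j}$ and $G_{s+1}=\{1\}$. A {\em nilmanifold} $G/\Gamma$ comes with a filtration and an adapted Mal'cev basis $X_1,\ldots,X_m$ of the Lie algebra. Every $a\in G$ is uniquely of the form $\exp(\tau_1X_1)\cdots\exp(\tau_mX_m)$. In the coordinates $\tau(a)=(\tau_1,\ldots,\tau_m)$, the lattice is $\Z^m$ and $G_j$ consists of the vectors supported on the last $\dim G_j$ places. Lebesgue measure is the Haar measure for which $\Gamma$ has covolume $1$. Integrals over $G/\Gamma$ are taken with respect to the invariant probability measure. The {\em complexity} is the largest height of a structure constant of the basis.

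The metric $d_G$ is the largest metric satisfying $d_G(a,b)\le\|\tau(ab^{-1})\|_\infty$. It is right invariant, and it induces a metric on $G/\Gamma$. The norm $\|F\|_{\Lip}$ is the sum of $\|F\|_\infty$ and the Lipschitz constant of $F$. A {\em horizontal character} is a continuous homomorphism $\chi:G\to\R$ with $\chi(\Gamma)\subseteq\Z$. It has the form $\chi(a)=u\cdot\tau(a)$ with $u\in\Z^m$, and we put $|\chi|=\|u\|_\infty$. The value of $\chi(a)$ modulo $1$ depends only on $a\Gamma$.

A map $g:\Z^D\to G$ is a {\em polynomial sequence} if, for every $j$, its $j$-fold derivatives take values in $G_j$. Here the derivative in direction $h$ is $g(v+h)g(v)^{-1}$. The polynomial sequences form a group, and they are exactly the products $\prod_\alpha g_\alpha^{\binom v\alpha}$ over multi-indices $\alpha$, with $g_\alpha\in G_{|\alpha|}$ \cite[Section 6]{GT}. It follows that composing $g$ with an integer polynomial map $\Z^{D'}\to\Z^D$ of degree at most $k$ gives a polynomial sequence for the filtration $(G_{\lceil j/k\rceil})_j$. We call this filtration the {\em $k$-stretch}. Stretching changes neither the basis nor the metric. All our filtrations have degree at most $s'=sk^2$.

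For $m,Q\ge2$ we write $\poly_m(Q)$ for a bound $Q^B$ in which $B$ depends only on $m,p,k$ and is elementary in $m$. The following facts hold for nilmanifolds of dimension at most $m$ and complexity at most $Q$. They come from \cite[Appendix A]{GT}. The dependence on $m$ in that appendix is made explicit in \cite[Appendix A]{TT} and \cite[Appendix B]{Leng}, where the exponents are at most $\exp(m^{O(1)})$.

\begin{itemize}
\item[(N1)] Call a closed connected subgroup $H\le G$ {\em $Q$-rational} if its Lie algebra is spanned by vectors with rational coordinates of height at most $Q$. For such an $H$, the space $H/(H\cap\Gamma)$ with the filtration $(H\cap G_j)_j$ is a nilmanifold of complexity $\poly_m(Q)$. Its Mal'cev basis can be chosen to have rational coordinates of height $\poly_m(Q)$ in the basis of $G$ \cite[Proposition A.10]{GT}.

\item[(N2)] Suppose that a homomorphism between the groups of two such nilmanifolds maps lattice into lattice, and that its differential has a rational matrix of height at most $Q$. Then the induced map of nilmanifolds is $\poly_m(Q)$-Lipschitz. Indeed, by \cite[Lemma A.2]{GT} the homomorphism is given in coordinates by polynomials with no constant term and with coefficients of size $\poly_m(Q)$.

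\item[(N3)] If $a\in G$ and $1\ne\gamma\in\Gamma$, then $d_G(a\gamma,a)\ge1/\poly_m(Q)$. Indeed, the first non-zero coordinate of $a\gamma a^{-1}$ equals that of $\gamma$ and so is a non-zero integer, and \cite[Lemma A.4]{GT} compares coordinates with distances.
\end{itemize}

We now state the two theorems that we quote. The first is a weak form of \cite[Theorem 1.1.2]{Man}.

\begin{theo}[Manners \cite{Man}]\label{inverse}
For $0<\sigma\le1/2$ there is a $K=E(1/\sigma)$ with the following property. If $q\ge K$ is prime and $f:\F_q\to[-1,1]$ has Gowers norm $\|f\|_{U^{s+1}}\ge\sigma$, then $\E\,f\phi\ge1/K$ for some $K$-structured $\phi:\F_q\to[-1,1]$.
\end{theo}

In \cite{Man} the dimension is polynomial in $1/\sigma$ and the other parameters are at most doubly exponential in a power of $1/\sigma$. The theorem there gives a polynomial map $\Z/q\Z\to G/\Gamma$. Such a map lifts to a polynomial sequence $g:\Z\to G$ for which $g(x)\Gamma$ has period $q$. Passing from the conventions of \cite{Man} for complexity and distance to ours costs an elementary amount (compare \cite{TT}). To make $\phi$ real, multiply it by a unit complex number and take the real part. To arrange $g(0)=1$, write $g(0)=a\gamma$ with $\gamma\in\Gamma$ and $\tau(a)\in[0,1)^m$, replace $g$ by $a^{-1}g\gamma^{-1}$, and translate $F$ by $a$. The Lipschitz norm stays elementary by \cite[Lemma A.5]{GT}.

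The second theorem is \cite[Theorem 2.9]{GT}, with the dependence on dimension from \cite[Appendix A]{TT}. We keep only the part of its conclusion that concerns the linear Taylor coefficient.

\begin{theo}[Green and Tao \cite{GT}; Tao and Ter\"av\"ainen \cite{TT}]\label{leibman}
Let $G/\Gamma$ have dimension at most $m$ and complexity at most $Q$, let $g:\Z\to G$ be a polynomial sequence, and let $n\ge\poly_m(Q)$. Suppose that
$$
\Big|\E_{j\in[n]}F(g(j)\Gamma)-\int F\Big|>\|F\|_{\Lip}/Q
$$
for some $F$. Then there is a horizontal character $\chi$ with $0<|\chi|\le\poly_m(Q)$ such that $\chi(g(1))-\chi(g(0))$ is within $\poly_m(Q)/n$ of an integer.
\end{theo}

\section{Proof of Lemma \ref{cover}}\label{seccover}

We first show that a Gowers norm controls $\Lambda$. This is the PET induction of Bergelson and Leibman \cite{BL}; see \cite{Pel} for finite fields. We include the proof because we need constants that do not depend on the coefficients or on $d$.

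\begin{claim}\label{pet}
There are $s\ge1$ and $c_0,C_0>0$, depending only on $p$ and $k$, such that for all primes $q>k$, all $f_1,\ldots,f_p:\F_q\to[-1,1]$ and all $i$,
$$
|\Lambda(f_1,\ldots,f_p)|\le C_0\big(\|f_i\|_{U^{s+1}}+1/q\big)^{c_0}.
$$
\end{claim}

\paragraph{Proof:}
By symmetry we may take $i=1$. Average over $y$ by first choosing a random line with a uniform base point and a uniform direction $u\in\F_q^d$. The restriction of $P_j-P_{j'}$ to the line is non-constant unless the top homogeneous part of $P_j-P_{j'}$ vanishes at $u$. By the Schwartz--Zippel lemma, this happens for some $j\ne j'$ with probability at most $p^2k/q$. It therefore suffices to treat polynomials in one variable whose pairwise differences are non-constant.

Choose $j$ to maximize $\deg(P_1-P_j)$ and replace $x$ by $x-P_j(y)$. After relabelling the functions other than $f_1$, the average becomes
\begin{equation}\label{avg}
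\E_{x,y}\,f_0(x)\prod_{j=1}^r f_j(x+Q_j(y)).
\end{equation}
Here the $Q_j$ and their pairwise differences are non-constant, and $Q_1$ has the largest degree. Call such a family admissible. Its {\em type} is $(n_k,\ldots,n_1)$, where $n_e$ is the number of distinct leading coefficients among its members of degree $e$. We bound (\ref{avg}) in the required form, with constants depending only on the type and on $r$. The proof is by induction on the type in the lexicographic order.

If $\deg Q_1=1$, then the $Q_j$ have distinct non-zero slopes. The usual $r$ applications of the Cauchy--Schwarz inequality \cite{Gow01} bound (\ref{avg}) by $\|f_1\|_{U^r}$.

Now let $\deg Q_1\ge2$. Choose a member $Q$ of the smallest degree. If all the degrees are equal, choose $Q$ with a leading coefficient different from that of $Q_1$ when this is possible, and take $Q=Q_1$ otherwise. By Cauchy--Schwarz and a shift of $x$, the square of (\ref{avg}) is at most
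$$
\E_h\,\E_{x,y}\prod_{j=1}^r f_j\big(x+Q_j(y)-Q(y)\big)\,f_j\big(x+Q_j(y+h)-Q(y)\big).
$$
Since $2\le\deg Q_1<q$, for each $j$ there is at most one $h$ for which $Q_1(y+h)-Q_j(y)$ is constant. Discard these values of $h$, which include $h=0$, at a cost of $r/q$. For every other $h$, the polynomial $Q_1(y+h)-Q(y)$ differs by a non-constant polynomial from each of the other $2r-1$. By the choice of $Q$, it is non-constant and has the largest degree among them.

Merge the factors whose polynomials differ by a constant, and let the factors with constant polynomials form the new $f_0$. We obtain an admissible family with at most $2r$ members, whose first function is still $f_1$. The entries $n_e$ with $e>\deg Q$ are unchanged, and the entry with $e=\deg Q$ drops by one. So the type has decreased. Only finitely many types occur for families with at most $2r$ members. The induction hypothesis and the monotonicity of the Gowers norms now complete the proof. \qed

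\paragraph{Proof of Lemma \ref{cover}:}
Put $\theta=\eta/10$. Choose $\sigma\le1/2$, with $1/\sigma$ polynomial in $1/\eta$, such that $pC_0(2\sigma)^{c_0}\le\eta\theta^p/2$. Let $K_1$ be given by Theorem \ref{inverse} and put $\beta=1/K_1$. We will take $K\ge\max(K_1,1/\sigma,2/(\eta\theta^p))$. Write $\clip(a)$ for the point of $[0,1]$ nearest to $a$.

Fix $i$. We approximate $1_{S_i}$ by a boosting procedure similar to that of \cite{TTV}. Start with $u_i=0$, and perform either of the following moves for as long as one is available.
\begin{enumerate}
\item If $\|1_{S_i}-u_i\|_{U^{s+1}}>\sigma$, apply Theorem \ref{inverse} to $1_{S_i}-u_i$ to get $\phi$, and replace $u_i$ by $\clip(u_i+\beta\phi)$.
\item If more than $\eta q$ elements $x\in S_i$ have $u_i(x)<2\theta$, replace $u_i$ by $\max(u_i,3\theta)$.
\end{enumerate}
Consider $\E(1_{S_i}-u_i)^2$, which is initially at most $1$. The first move lowers it by at least $2\beta^2-\beta^2=\beta^2$, because clipping can only bring a function closer to $1_{S_i}$. The second move raises $(1_{S_i}-u_i)^2$ by at most $9\theta^2$ at each point outside $S_i$, and does not raise it on $S_i$. At each of the more than $\eta q$ elements in question it lowers it by at least $(1-2\theta)^2-(1-3\theta)^2\ge\theta$. The net decrease is at least $\eta\theta-9\theta^2=\theta^2$.

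So the procedure stops, after at most $K_1^2$ moves of the first kind. The final $u_i$ is a function of the corresponding functions $\phi$, with Lipschitz constant at most $K_1^2\beta=K_1$ in the supremum metric. Put $t_i=\clip(2-u_i/\theta)$. By $(*)$ this function is $K$-structured for a suitable $K=E(1/\eta)$. It vanishes wherever $u_i\ge2\theta$, and the second move is unavailable, so $\E\,1_{S_i}t_i\le\eta$.

The first move is also unavailable. Replacing the functions $1_{S_i}$ by the $u_i$ one at a time and using Claim \ref{pet}, we get
$$
\Lambda(u_1,\ldots,u_p)\le1/K+pC_0(2\sigma)^{c_0}\le\eta\theta^p .
$$
If $\sum_it_i(\psi_i(v))<1$, then $u_i(\psi_i(v))>\theta$ for every $i$. By Markov's inequality this happens for at most an $\eta$ fraction of the $v\in V$. \qed

\section{Proof of Lemma \ref{repair}}\label{secrepair}

We begin with two claims about periodic sequences. Results of this kind for one variable appear in \cite{CS}. The bounds below do not depend on the number $D$ of variables. Call a periodic sequence $g:\Z^D\to G$ {\em $\eta$-equidistributed} if
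$$
\Big|\E_{v\in\F_q^D}F(g(v)\Gamma)-\int F\Big|\le\eta\|F\|_{\Lip}
$$
for every Lipschitz function $F$. Say that a horizontal character $\chi$ {\em annihilates} $g$ if $\chi(g(v))\in\Z$ for all $v$.

\begin{claim}\label{annihilate}
Let $G/\Gamma$ have dimension at most $m$ and complexity at most $Q$, and let $q\ge\poly_m(Q)$. If a periodic sequence $g:\Z^D\to G$ is not $(1/Q)$-equidistributed, then it is annihilated by a horizontal character $\chi$ with $0<|\chi|\le\poly_m(Q)$.
\end{claim}

\paragraph{Proof:}
Let $\chi$ be any horizontal character. Then $\chi\circ g$ is a real polynomial of degree at most $s'<q$. Let $f$ be its reduction modulo $1$, and let $\partial$ be the difference operator in a coordinate direction. Periodicity gives
$$
0=\big((1+\partial)^q-1\big)f=\sum_{j=1}^{s'}\binom qj\partial^jf .
$$
Each of these binomial coefficients is divisible by $q$. So $(1+\partial U(\partial))\,q\partial f=0$ for some integer polynomial $U$. Since $\partial$ acts nilpotently, $q\partial f=0$. This holds in every coordinate direction, and $f(0)=0$, so $qf=0$. Thus $q\,\chi\circ g$ is integer valued. Its reduction modulo $q$ is a polynomial $f_\chi$ over $\F_q$ of degree at most $s'$, with $f_\chi(0)=0$.

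Now let $F$ witness the failure of equidistribution, with $\|F\|_{\Lip}=1$. If $u\in\{0,\ldots,q-1\}^D$ and $j\in[q]$ are uniform, then the mean of $F(g(ju)\Gamma)$ differs from $\E_vF(g(v)\Gamma)$ by at most $2/q\le1/(4Q)$. Hence at least a $1/(8Q)$ fraction of the vectors $u$ satisfy
$$
\Big|\E_{j\in[q]}F(g(ju)\Gamma)-\int F\Big|>\frac1{2Q}.
$$
For each such $u$ apply Theorem \ref{leibman} to $j\mapsto g(ju)$. We get a character $\chi$ with $0<|\chi|\le Q'$ and $f_\chi(u)\in\{-Q',\ldots,Q'\}$, where $Q'=\poly_m(Q)$ is an integer. By the pigeonhole principle, one of these polynomials $f_\chi$ takes a single value on at least a $1/(8Q(2Q'+1)^{m+1})$ fraction of $\F_q^D$. Since $q\ge\poly_m(Q)$, this fraction exceeds $s'/q$. By the Schwartz--Zippel lemma $f_\chi$ is constant, and hence zero. So $\chi$ annihilates $g$. \qed

\begin{claim}\label{kernel}
Suppose that $\chi$ annihilates a periodic sequence $g:\Z^D\to G$ and that $0<|\chi|<q$. Then $\ker\chi$ is a $|\chi|$-rational subgroup of codimension one. Moreover, there is a periodic sequence $g':\Z^D\to\ker\chi$, for the induced filtration, with $g'(v)\Gamma=g(v)\Gamma$ for all $v$.
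\end{claim}

\paragraph{Proof:}
The subgroup $\ker\chi$ is the exponential of the kernel of the differential of $\chi$, which gives the first statement. Write $\chi(\Gamma\cap G_j)=r_j\Z$, where $0\le r_j\le|\chi|<q$. These groups decrease as $j$ grows.

The polynomial sequence $v\mapsto g(qv)$ takes values in $\Gamma$, so its $j$-fold derivatives lie in $\Gamma\cap G_j$. Hence $\chi(g(qv))=\sum_\alpha c_\alpha\binom v\alpha$ with $c_\alpha\in r_{|\alpha|}\Z$. As an identity of real polynomials,
$$
\chi(g(v))=\sum_\alpha c_\alpha\binom{v/q}{\alpha}.
$$
The polynomial $\binom{v/q}\alpha$ has degree $|\alpha|$ and maps $\Z^D$ into $\Z[1/q]$. It is therefore a $\Z[1/q]$-combination of the $\binom v\beta$ with $|\beta|\le|\alpha|$. It follows that $\chi(g(v))=\sum_{\beta\ne0}a_\beta\binom v\beta$ with $a_\beta\in r_{|\beta|}\Z[1/q]$.

Each $a_\beta$ is also an integer, because $\chi$ annihilates $g$. Since $r_{|\beta|}$ is either zero or coprime to $q$, we conclude that $a_\beta\in r_{|\beta|}\Z$. Choose $\gamma_\beta\in\Gamma\cap G_{|\beta|}$ with $\chi(\gamma_\beta)=a_\beta$, and put $\gamma(v)=\prod_{\beta\ne0}\gamma_\beta^{\binom v\beta}$. This is a polynomial sequence with values in $\Gamma$, with $\gamma(0)=1$ and $\chi\circ\gamma=\chi\circ g$. So $g'=g\gamma^{-1}$ has the required properties. \qed

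\bigskip

We now fix $K$-structured weights $w_1,\ldots,w_p$ and put $m=pK$. Lift each $P_i$ to an integer polynomial of degree at most $k$ with zero constant term, so that $\psi_i$ is defined on $\Z^{1+d}$. For a group $G$, let $\pi_i:G^p\to G$ be the $i$th projection and let $\Delta:G\to G^p$ be the diagonal map. We use the same symbols for the induced maps of nilmanifolds.

\begin{definition}[Model]\label{model}
A {\em model of size $R\ge2$} for the weights consists of the following data.
\begin{enumerate}
\item A nilmanifold $G/\Gamma$ of degree $s$, dimension at most $m$ and complexity at most $R$, a periodic sequence $g:\Z\to G$, and functions $W_i$ with $\|W_i\|_{\Lip}\le R$ and $w_i(x)=W_i(g(x)\Gamma)$.
\item An $R$-rational subgroup $H$ of $G^p$ that contains $\Delta(G)$. It carries the $k$-stretch of the filtration induced from $G^p$.
\item A periodic sequence $\bg:\Z^{1+d}\to H$ with $\pi_i(\bg(v))\Gamma=g(\psi_i(v))\Gamma$ for all $i$ and $v$.
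\end{enumerate}
\end{definition}

Any data as in item 1 can be completed to a model by taking $H=G^p$ and $\bg=(g\circ\psi_i)_{i\le p}$. We call this the {\em full} model. Taking the product of the nilmanifolds of the $w_i$, we obtain a full model of size $R_0=E(K)$. We may assume that $R_0\ge40p$.

Given a model, put $\Gamma_H=H\cap\Gamma^p$, $X=H/\Gamma_H$ and $\xi(v)=\bg(v)\Gamma_H$. We regard $X$ as a subset of $(G/\Gamma)^p$. Since $P_i(0)=0$ for all $i$,
\begin{equation}\label{diag}
\pi_i(\xi(v))=g(\psi_i(v))\Gamma\qquad\mbox{and}\qquad\xi(z,0)=\Delta(g(z)\Gamma).
\end{equation}
For each $i$ define
$$
H^{(i)}=\{(h,h')\in H\times H:\pi_i(h)=\pi_i(h')\},\qquad Y_i=H^{(i)}/(H^{(i)}\cap\Gamma^{2p})\subseteq X\times X .
$$
We give $H^{(i)}$ the $k^2$-stretch of the filtration induced from $G^{2p}$. Because $H$ contains the diagonal, there are homomorphisms $\iota_1,\iota_2:H\to H^{(i)}$ given by $\iota_1(h)=(h,\Delta\pi_ih)$ and $\iota_2(h)=(\Delta\pi_ih,h)$. Their images generate $H^{(i)}$, since
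\begin{equation}\label{generate}
(h,h')=\iota_1(h)\,\iota_1(\Delta\pi_ih)^{-1}\,\iota_2(h')\qquad\mbox{for }(h,h')\in H^{(i)}.
\end{equation}
In the same way, the images of their differentials span the Lie algebra of $H^{(i)}$. So $H^{(i)}$ is $R$-rational in $G^{2p}$.

By (N1), the nilmanifolds $X$ and $Y_i$ have complexity $\poly_m(R)$. Consider the maps $\pi_i:H\to G$ and $\Delta:G\to H$, the maps $\iota_1,\iota_2$, and the two projections $H^{(i)}\to H$. All of them send lattice into lattice. By Cramer's rule their differentials have matrices of height $\poly_m(R)$ in the Mal'cev bases. Using (N2) and (N3), we can fix a number $B\ge1$, elementary in $m$ and independent of $R$, such that in every model of size $R$:
\begin{itemize}
\item $X$ and the $Y_i$ have complexity at most $R^B$;
\item the maps of nilmanifolds induced by the homomorphisms just listed are $R^B$-Lipschitz;
\item $d_H(h\gamma,h)\ge R^{-B}$ whenever $h\in H$ and $1\ne\gamma\in\Gamma_H$.
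\end{itemize}
We set
\begin{equation}\label{defA}
A=2(B+2)(pm+2)+B+3 .
\end{equation}

Next we define a sequence on $Y_i$. Put $v_i(z,y)=(z-P_i(y),y)$, so that $\psi_i(v_i(z,y))=z$. The map $v_i$ is a bijection both of $\Z^{1+d}$ and of $V$. For $(z,y,y')\in\Z^{1+2d}$ write $a=\bg(v_i(z,y))$ and $a'=\bg(v_i(z,y'))$, and let
$$
\bh_i(z,y,y')=\Big(a,\ a'\,\Delta\big(\pi_i(a')^{-1}\pi_i(a)\big)\Big).
$$
This is a polynomial sequence in $H^{(i)}$, and it equals $1$ at the origin. Both $\pi_i(a)$ and $\pi_i(a')$ lie in $g(z)\Gamma$, so the last factor lies in $\Delta(\Gamma)\subseteq\Gamma_H$. The image of $\bh_i(z,y,y')$ in $Y_i$ is therefore
\begin{equation}\label{pair}
\big(\xi(v_i(z,y)),\ \xi(v_i(z,y'))\big).
\end{equation}
In particular $\bh_i$ is periodic.

\begin{claim}\label{regular}
If $q\ge E(K)$, then there is a model of size $R$, with $R_0\le R\le E(K)$, in which every $\bh_i$ is $R^{-A}$-equidistributed in $Y_i$.
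\end{claim}

\paragraph{Proof:}
Start with the full model of size $R_0$. Suppose that the current model has size $R$ and that some $\bh_i$ is not $R^{-A}$-equidistributed. By Claim \ref{annihilate}, applied with $Q=R^A$ and dimension at most $2pm$, the sequence $\bh_i$ is annihilated by a non-zero horizontal character $\chi$ of $H^{(i)}$ with $|\chi|\le\poly_m(R^A)$.

By (\ref{diag}), the points $\iota_1(\xi(v))$ and $\iota_2(\xi(v))$ are of the form (\ref{pair}), with $y'=0$ and $y=0$ respectively. So both $\chi\circ\iota_1$ and $\chi\circ\iota_2$ annihilate $\bg$. By (\ref{generate}) at least one of them is non-zero. Call it $\chi_1$, and put $\chi_0=\chi_1\circ\Delta$. By (\ref{diag}) again, $\chi_0$ annihilates $g$. Both $|\chi_0|$ and $|\chi_1|$ are at most $\poly_m(R^A)$. There are two cases.

If $\chi_0=0$, then $\ker\chi_1$ contains $\Delta(G)$. We replace $H$ by $\ker\chi_1$, and replace $\bg$ by the sequence given by Claim \ref{kernel}. The data in item 1 of Definition \ref{model} are unchanged.

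If $\chi_0\ne0$, we replace $G$ by $\ker\chi_0$, replace $g$ by the sequence given by Claim \ref{kernel}, and restrict the $W_i$ to the new nilmanifold. The new complexity and Lipschitz norms are bounded using (N1) and (N2). We then pass to the full model.

In both cases we obtain a model of size $R^{AB_1}$, where $B_1$ is elementary in $m$ and independent of $R$. Enlarging $B_1$, we may assume that the step is valid whenever $q>R^{AB_1}$. The pair $(\dim G,\dim H)$ has decreased in the lexicographic order. So the process stops after fewer than $T=(m+1)(pm+1)$ steps, provided that $q>R_0^{(AB_1)^T}$. The last quantity is elementary in $K$, and it also bounds the final size. \qed

\bigskip

Fix the model given by Claim \ref{regular}. The next claim expresses the fact that the measure on $Y_i$ makes the two coordinates independent once their common image in $G/\Gamma$ is given.

\begin{claim}\label{fibre}
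Let $F:X\to\R$ be continuous. Suppose that $\int_XF\cdot(\phi\circ\pi_i)=0$ for every continuous $\phi:G/\Gamma\to\R$. Then the function $(\omega,\omega')\mapsto F(\omega)F(\omega')$ has integral zero over $Y_i$.
\end{claim}

\paragraph{Proof:}
Let $N$ be the kernel of $\pi_i$ on $H$, and let $\Gamma_N=N\cap\Gamma_H$. The subgroup $N$ is connected and rational, and $H=\Delta(G)\ltimes N$ and $\Gamma_H=\Delta(\Gamma)\ltimes\Gamma_N$. Similarly $H^{(i)}\cong G\ltimes(N\times N)$, with lattice $\Gamma\ltimes(\Gamma_N\times\Gamma_N)$. Define
$$
\bar F(a\Gamma)=\int_{N/\Gamma_N}F(\Delta(a)u\Gamma_H)\,du .
$$
This is a well defined continuous function on $G/\Gamma$, because conjugation by $\Delta(\Gamma)$ preserves the invariant probability measure on $N/\Gamma_N$. Integrating first over the fibres above $G/\Gamma$ gives
$$
\int_XF\cdot(\phi\circ\pi_i)=\int_{G/\Gamma}\bar F\phi\qquad\mbox{and}\qquad\int_{Y_i}F(\omega)F(\omega')=\int_{G/\Gamma}\bar F^2 .
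$$
Now take $\phi=\bar F$. \qed

\bigskip

We can now define the perturbation. Put $\rho=R^{-B-2}$ and $L=\rho^{-pm-2}$, and write $a_+=\max(a,0)$. Let $h$ be a random element of $H$ with density $c\,(\rho-d_H(h,1))_+$, where $c$ is the normalizing constant. On the cube $\|\tau(h)\|_\infty\le\rho/2$ this density is at least $c\rho/2$. Hence $c\le2\rho^{-pm-1}$.

For $\omega=a\Gamma_H$, the random point $h\omega\in X$ has density $c\sum_{\gamma\in\Gamma_H}(\rho-d_H(b\gamma,a))_+$ at the point $b\Gamma_H$. Here we used that $H$ is unimodular and that $d_H$ is right invariant. At most one term of the sum is non-zero, since $2\rho\le R^{-B}$. So the density of $h\omega$ is $\kappa(\omega,\cdot)$, where
$$
\kappa(\omega,\omega')=c\,\big(\rho-d_X(\omega,\omega')\big)_+ .
$$
The function $\kappa$ is symmetric, and $\|\kappa(\omega,\cdot)\|_{\Lip}\le2c\le L$. By (\ref{defA}),
\begin{equation}\label{error}
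4L^2R^{B-A}=4R^{-3}\le R^{-2}.
\end{equation}
For the given functions $t_i:\F_q\to[0,1]$ and for $\omega\in X$ define
$$
T_i(\omega)=\E_{v\in V}\,\kappa(\omega,\xi(v))\,t_i(\psi_i(v)).
$$
The following estimates hold at every point of $X$, with no exceptional set.

\begin{claim}\label{smooth}
For all $\omega,\omega'\in X$ and all $i$:
\begin{enumerate}
\item $|\E_v\,\kappa(\omega,\xi(v))-1|\le1/R$;
\item if $\pi_i(\omega)=\pi_i(\omega')$, then $|T_i(\omega)-T_i(\omega')|\le1/R$.
\end{enumerate}
\end{claim}

\paragraph{Proof:}
The first projection $Y_i\to X$ comes from a surjective homomorphism, so it preserves the invariant measures. Composing $\kappa(\omega,\cdot)$ with it gives a function on $Y_i$ with integral $1$ and Lipschitz norm at most $LR^B$. Also, $v_i(z,y)$ is uniform in $V$ when $(z,y)$ is. So item 1 follows from Claim \ref{regular} and (\ref{error}).

For item 2 put $F=\kappa(\omega,\cdot)-\kappa(\omega',\cdot)$. We have $\pi_i(h\omega)=\pi_i(h\omega')$ for every $h\in H$, so $F$ satisfies the hypothesis of Claim \ref{fibre}. By the Cauchy--Schwarz inequality,
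\begin{eqnarray*}
|T_i(\omega)-T_i(\omega')|^2&=&\big|\E_z\,t_i(z)\,\E_yF(\xi(v_i(z,y)))\big|^2\\
&\le&\E_{z,y,y'}\,F(\xi(v_i(z,y)))\,F(\xi(v_i(z,y'))).
\end{eqnarray*}
The right side is the average, over the points (\ref{pair}), of a function on $Y_i$ with Lipschitz norm at most $4L^2R^B$. By Claim \ref{fibre} this function has integral zero. By Claim \ref{regular} and (\ref{error}) the average is at most $R^{-2}$. \qed

\paragraph{Proof of Lemma \ref{repair}:}
Choose $K'=E(K)$ so large that Claim \ref{regular} applies whenever $q\ge K'$, and so that $K'\ge\max(m,2LR^B)$ for every size $R$ which that claim allows. Define
$$
\tilde t_i(z)=\min\big(1,\ T_i(\Delta(g(z)\Gamma))\big).
$$
The function $T_i$ is non-negative and $L$-Lipschitz, and $\Delta$ is $R^B$-Lipschitz. So $\tilde t_i$ takes values in $[0,1]$ and is $K'$-structured. By item 1 of Claim \ref{smooth} we have $T_i\le1+1/R$. By (\ref{diag}), the points $\xi(v)$ and $\Delta(g(\psi_i(v))\Gamma)$ have the same image under $\pi_i$. So item 2 of Claim \ref{smooth} gives
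\begin{equation}\label{close}
|\tilde t_i(\psi_i(v))-T_i(\xi(v))|\le2/R\qquad\mbox{for every }v\in V.
\end{equation}

The $t_i$ form a $(1/K')$-almost cover, and $0\le\kappa\le L$. Hence for every $\omega\in X$,
$$
\sum_iT_i(\omega)\ge\E_v\,\kappa(\omega,\xi(v))-L/K'\ge1-2/R .
$$
With (\ref{close}) and $R\ge40p$, this gives $\sum_i\tilde t_i(\psi_i(v))\ge1-(2p+2)/R\ge7/8$ for every $v$. This is item 1 of the lemma.

If $\kappa(\xi(v),\xi(v'))\ne0$, then $d_X(\xi(v),\xi(v'))<\rho$. In that case $w_i(\psi_i(v))$ and $w_i(\psi_i(v'))$ differ by at most $R\cdot R^B\rho=1/R$. We now use (\ref{close}) with $w_i\ge0$ and $\E\,w_i=1$, then this observation, and then item 1 of Claim \ref{smooth} with the symmetry of $\kappa$. We obtain
\begin{eqnarray*}
\E\,w_i\tilde t_i&\le&\frac2R+\E_{v,v'}\,w_i(\psi_i(v))\,\kappa(\xi(v),\xi(v'))\,t_i(\psi_i(v'))\\
&\le&\frac2R+\E_{v'}\Big(w_i(\psi_i(v'))+\frac1R\Big)\,t_i(\psi_i(v'))\,\E_v\,\kappa(\xi(v),\xi(v'))\\
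&\le&\frac2R+\Big(1+\frac1R\Big)\Big(\E\,w_it_i+\frac1R\Big)\ \le\ \E\,w_it_i+\frac5R .
\end{eqnarray*}
Summing over $i$ and using $5p/R\le1/8$ gives item 2 of the lemma. \qed

\section{Concluding Remarks and Open Problems}\label{concluding}

\begin{itemize}

\item Theorem \ref{main} also gives a bound of the same form for an integer system in every cyclic group $\Z/n\Z$. Take the entries of $b$ in $[n]$. The solutions of $Mx\equiv b$ in $[n]^p$ are then the integer solutions of the systems $Mx=b+nj$ with $\|j\|_\infty\le p\|M\|+1$. The bound in Theorem \ref{main} does not depend on the right hand side, so we can apply it to each of these systems with $\delta/(2p\|M\|+3)^\ell$ in place of $\delta$.

\item We do not improve the known bound for a single equation, and a large gap remains. Behrend's construction shows only that $1/\epsilon\ge(1/\delta)^{c\log(1/\delta)}$ is necessary for three-term progressions (see \cite{Sha}). In our proof each round costs a bounded number of exponentials, and the tower comes from the number of rounds. A better inverse theorem would therefore affect only the constant $C$. It would be very interesting to obtain a tower of bounded height, even for $x+y=z$.

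\item The removal lemmas of \cite{Sha,KSV2} hold over all finite fields, whereas Theorems \ref{field} and \ref{polythm} are proved only for prime fields. The iteration in Section \ref{overview} applies to any class of functions that satisfies $(*)$ and Lemmas \ref{cover} and \ref{repair}. For fields of fixed, sufficiently large characteristic, the inverse theorem of Mili\'cevi\'c \cite{Mil} is a natural replacement for Theorem \ref{inverse}. We do not know whether Theorem \ref{field} holds over all finite fields with $C$ depending only on $p$.

\item We used the form $x+P_i(y)$ to control $\Lambda$ by a Gowers norm, to parametrize the fibres of $\psi_i$ by polynomials, and to find the diagonal inside the orbit. It is natural to ask whether a removal lemma holds for the $\F_q$-points of every absolutely irreducible variety of bounded degree in affine $p$-space.

\end{itemize}

\end{document}
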